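\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\g}{\mathfrak g}
\newcommand{\T}{\mathbb T}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\KK}{\mathcal K}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Normal subgroups of anisotropic groups]{The Margulis--Platonov problem over arbitrary fields of characteristic zero for groups of Hermitian type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an absolutely almost simple simply connected anisotropic group over a field $K$ of characteristic zero. Suppose that over some quadratic extension $G$ has a proper parabolic subgroup with commutative unipotent radical. We prove that every noncentral normal subgroup of $G(K)$, of finite index or not, contains an elementary congruence subgroup. Its level is a nonzero ideal in a subring of $K$ that records the valuations at which the group is bounded. In particular, $G(K)$ has a smallest noncentral normal subgroup precisely when there are no such valuations. The theorem covers norm one groups of division algebras with a quadratic subfield, unitary groups of the second kind in at least two variables over division algebras of any degree, and the groups of types $E_6$ and $E_7$ split by a quadratic extension. The proof is uniform and uses no local-global principle.
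\end{abstract}

\maketitle

\section{Main Theorem}\label{S:Main}

Let $G$ be an absolutely almost simple simply connected group over a field $K$. For a number field $K$, work on the Congruence Subgroup Problem starts from the Margulis--Platonov conjecture (MP): every noncentral normal subgroup of $G(K)$ is open with respect to the nonarchimedean places at which $G$ is anisotropic. Thus A.S.~Rapinchuk \cite{Rap} deduces from (MP) that the $S$-congruence kernel is trivial for suitable sets $S$ of positive density. The conjecture was proved for spinor groups by Kneser \cite{Kn}, for groups of rank at least two split by a quadratic extension by Chernousov \cite{Ch}, and for inner forms of type $A$ by Segev and Seitz \cite{Se}, \cite{SS}. The recent preprint \cite{OAI} settles all cases over number fields.

The question makes sense over any field. For isotropic $G$, Tits \cite{Ti} showed that every noncentral normal subgroup contains the subgroup generated by the unipotent elements (we assume characteristic zero throughout). For anisotropic $G$, a valuation at which $G(K)$ is bounded produces congruence subgroups, cf.\ \cite[Ch.~V]{Ar}, and one wants to know whether there is any other source of normal subgroups. The closest earlier results are those of Rapinchuk, Segev and Seitz \cite{RS}, \cite{RSS}. They construct valuations from normal subgroups of \emph{finite index} in the multiplicative group of a division algebra, under conditions on the commuting graph of the quotient. Over a general field, normal subgroups may well have infinite index, and the Hasse principle, strong approximation and Margulis' normal subgroup theorem are all unavailable. We will treat arbitrary normal subgroups for the following class of groups.

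We say that a $K$-anisotropic group $G$ is of \emph{Hermitian type} if there is a quadratic extension $F=K(\omega)$, $\omega^2=d$, such that $G_F$ has a proper parabolic subgroup $P$ with commutative unipotent radical. Anisotropic groups in the following list are of this kind:
\begin{itemize}
\item $\SL_{1,D}$, where the division algebra $D$ contains a quadratic extension of $K$;
\item $\mathrm{SU}_n(D,h)$, $n\ge2$, where $D$ is any division algebra with an involution of the second kind;
\item the groups of quadratic forms, and of hermitian and skew-hermitian forms over quaternion algebras;
\item all groups of types $A$, $B$, $C$, $D$, $E_6$, $E_7$ split by a quadratic extension.
\end{itemize}

Some notation is needed for the statement. A bar denotes conjugation in $F/K$, and $\T$ is the norm one torus of $F/K$. Let $Y=\mathrm R_{F/K}(G_F/P)$, with base point $o$. A point $x\in Y(K)$ is a parabolic $F$-subgroup $P_x$. It is opposite to $\bar P_x$ (Lemma \ref{L:opp}), so it defines a grading $\g_F=\g_x^-\oplus\g_x^0\oplus\g_x^+$ of the Lie algebra of $G$, with $\g_x^+$ the nilradical of $\mathrm{Lie}\,P_x$. For $z\in\T(K)$, the \emph{rotation} $c_x(z)$ is the $K$-automorphism of $G$ acting on these summands by $z^{-1},1,z$. The ratio $c_x(z)c_y(z)^{-1}$ is canonically an element of $G(K)$ (see \S\ref{S:Quat}). Let $G(K)^+$ be the subgroup generated by all such ratios.

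Next, let $A\subset\mathrm{End}_K\,\g$ be the subring generated by the adjoint group $G_{\rm ad}(K)$, and put $R=A\cap K$. Let $\mathcal A$ be the set of nontrivial valuations of $K$, of any rank, for which $G_{\rm ad}(K)$ is bounded. The ring $R$ has fraction field $K$, it is bounded exactly at the valuations in $\mathcal A$, and $R=K$ if and only if $\mathcal A=\varnothing$ (Lemma \ref{L:ring}). For a number field, $\mathcal A$ is the set of places in (MP). Fix a $K$-basis of $\g_o^-$ and let $\Lambda$ be its $R$-span. An ideal $\mathfrak a\subset R$ defines the \emph{principal congruence subgroup}
$$
G(\mathfrak a)=\{g\in G(K)\mid \Ad g\in 1+\mathfrak aA\},
$$
and the \emph{elementary congruence subgroup} $E(\mathfrak a)$, which is the normal closure in $G(K)$ of the elements
$$
c_{\exp(\xi)o}(z)\,c_o(z)^{-1},\qquad \xi\in\mathfrak a\Lambda,\ \ z\in\T(K).
$$
For $G=\SL_{1,D}$ and $F\subset D$, these are the commutators $[1+u,w]$, where $w\in F^\times$, and $u$ anticommutes with $\omega$ and has coordinates in $\mathfrak a$.

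\begin{thm}\label{T:Main}
Let $K$ be any field of characteristic zero, and let $G$ be an absolutely almost simple simply connected anisotropic $K$-group of Hermitian type. A normal subgroup of $G(K)$ is noncentral if and only if it contains $E(\mathfrak a)$ for some nonzero ideal $\mathfrak a$ of $R$.
\end{thm}

The first consequence is an anisotropic counterpart of the theorem of Tits.

\begin{cor}\label{C:Tits}
If $\mathcal A=\varnothing$, then $G(K)^+$ is the smallest noncentral normal subgroup of $G(K)$. If $\mathcal A\ne\varnothing$, then the intersection of the noncentral normal subgroups is central.
\end{cor}

\begin{cor}\label{C:Sp}
Let $G=\mathrm{SU}_n(Q,h)$, $n\ge 1$, be the group of type $C_n$ attached to an anisotropic hermitian form over a quaternion division algebra. Then $G(K)$ has no proper noncentral normal subgroups if and only if $\mathcal A=\varnothing$.
\end{cor}

When $\mathcal A$ is finite, we obtain an analogue of the centrality of the congruence kernel.

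\begin{cor}\label{C:Centr}
In Theorem \ref{T:Main}, suppose that $\mathcal A$ is finite. For every noncentral normal subgroup $N$ of $G(K)$ there is a nonzero ideal $\mathfrak b$ with $[G(\mathfrak b),c_o(\T(K))]\subset N$.
\end{cor}

These results have definite limits. They leave out the types $G_2$, $F_4$, $E_8$ and groups such as $\SL_{1,D}$ for $D$ of odd degree. They do not compute $G(K)/G(K)^+$ in general, which is the analogue of the Kneser--Tits problem. Their interest lies in fields other than number fields, and they do not bear on Serre's conjecture for finite $S$.

The proof has two parts. In \S\ref{S:Cond} we show that $N$ contains some $E(\mathfrak a)$ as soon as a single rotation $c_x(z_0)$ is independent of $x$ modulo $N$. Here unipotent elements of the isotropic group $G(F)$ replace the missing ones of $G(K)$. In \S\ref{S:Proof} we produce $z_0$ by working at the generic point of $Y$. For this we use the subgroups of type $A_1$ constructed in \S\ref{S:Quat}, a notion of level for subgroups of $\T(K)$ (\S\ref{S:Level}), and an identity in quaternion algebras (\S\ref{S:Rhomb}).

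\section{Construction of quaternionic subgroups}\label{S:Quat}

\subsection{Rotations}
The use of $P\cap\bar P$ to study anisotropic groups goes back to Weisfeiler \cite{We}.

\begin{lemma}\label{L:opp}
Let $H$ be an anisotropic semisimple $K$-group and $P'\subset H_F$ a parabolic subgroup. Then $P'$ and $\bar P'$ are opposite.
\end{lemma}
\begin{proof}
The group $P'\cap\bar P'$ is defined over $K$, so its unipotent radical is trivial. Hence its set of roots with respect to a maximal torus is symmetric. A root of the unipotent radical of either parabolic is therefore not a root of the other one, and this means that they are opposite.
\end{proof}

Identify $\T_F$ with $\mathbb G_m$, so that conjugation acts on $\T(F)=F^\times$ by $\zeta\mapsto\bar\zeta^{-1}$. Form $\tilde G=G\rtimes\T$ by means of the rotations about $o$, and let $c_o\colon\T\to\tilde G$ now denote the inclusion. For $x\in Y(K)$, put $c_x=sc_os^{-1}$, where $s\in G(\bar K)$ carries $(P,\bar P)$ to $(P_x,\bar P_x)$. This does not depend on $s$, so it is defined over $K$. We have $c_x(z)c_y(z)^{-1}\in G(K)$ and $gc_xg^{-1}=c_{gx}$ for $g\in\tilde G(K)$. The map $(x,z)\mapsto c_x(z)$ is regular for $x$ in an open subset of $Y$ containing $Y(K)$. Let $h_x\in\omega\g$ be the element for which $\ad h_x=\pm1$ on $\g_x^{\pm}$. We call $\exp(\g_x^-)x$ the \emph{big cell} of $x$; it is the set of $K$-points of an open affine space in $Y$.

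Recall that $G(K)$ is Zariski-dense in $G$. Hence so is any noncentral normal subgroup of $G(K)$.

\begin{lemma}\label{L:ring}
The fraction field of $R$ is $K$, and $A\subset\epsilon^{-2}M_n(R)$ in a basis of $\g$, for some nonzero $\epsilon\in R$. A nontrivial valuation lies in $\mathcal A$ if and only if $R$ is bounded for it. Moreover, $R=K$ if and only if $\mathcal A=\varnothing$.
\end{lemma}
\begin{proof}
By Burnside's theorem $KA=\mathrm{End}\,\g$, so $A$ is a prime PI ring with center $R$. Let $K_0$ be the fraction field of $R$. By Posner's theorem \cite[\S1.7]{Ro}, $K_0A$ is central simple over $K_0$. Hence $K_0A\otimes_{K_0}K=\mathrm{End}\,\g$, and the traces of elements of $A$ lie in $K_0$. Applying this to $c_o(z)$, we get $z+\bar z\in K_0$ for $z\in\T(K)$. For $z=(1+t\omega)/(1-t\omega)$ this gives $dt^2\in K_0$ for all $t\in K$, so $K_0=K$.

Choose $0\ne\epsilon\in R$ with $\epsilon e_{kl}\in A$ for all matrix units $e_{kl}$. For $a\in A$ we have $\epsilon^2a_{kl}=\sum_j\epsilon e_{jk}\,a\,\epsilon e_{lj}\in R$. So $R$ is bounded if and only if $A$ is. Finally, if $R\ne K$, then $R$ is not a field and lies in a nontrivial valuation ring.
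\end{proof}

\subsection{Subgroups through two points}
We recall the standard facts on a reductive Lie algebra $\mathfrak l$ over an algebraically closed field of characteristic zero with an inner grading $\mathfrak l^-\oplus\mathfrak l^0\oplus\mathfrak l^+$; see \cite[Ch.~VIII, \S7]{He}, \cite{KR}, \cite{Mo}. There are commuting $\mathfrak{sl}_2$-triples $(X_k^+,H_k,X_k^-)$, $1\le k\le r$, with $X_k^\pm\in\mathfrak l^\pm$, attached to strongly orthogonal long roots. Every semisimple element of $\mathfrak l^-\oplus\mathfrak l^+$ is conjugate under the Levi subgroup to some $\sum\alpha_k(X_k^++X_k^-)$. If $\mathfrak l$ is simple, the coefficients of $\prod_k(T-\alpha_k^2)$ are the values of invariant polynomials on $\mathfrak l^-\oplus\mathfrak l^+$.

For a pure quaternion $j$ with $j^2=d$ and $w=a+b\omega$, write $w(j)=a+bj$. Let $\re$ be half the reduced trace. For two such quaternions put
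$$
\sigma(j,j')=1-\bigl(\re(jj')/d\bigr)^2 .
$$

\begin{lemma}\label{L:poly}
Let $\mathfrak l\subset\g$ be the Lie algebra of a reductive $K$-subgroup, and let $\mathfrak l_F=\mathfrak l^-\oplus\mathfrak l^0\oplus\mathfrak l^+$ be an inner grading with $\overline{\mathfrak l^-}=\mathfrak l^+$. Let $\xi\in\mathfrak l^-$.
\begin{enumerate}
\item Over $\bar K$ we have $\xi=\sum\alpha_kX_k^-$ and $\bar\xi=\sum\alpha_kX_k^+$ for some commuting triples with $X_k^\pm\in\mathfrak l^\pm$, where the $\alpha_k^2$ are nonzero and distinct.
\item The span of these triples is the Lie algebra of the image of a $K$-homomorphism with finite kernel
$$
\iota\colon\prod_l\mathrm R_{L_l/K}\SL_{1,Q_l}\longrightarrow G,
$$
where $Q_l$ is a quaternion division algebra over a finite extension $L_l$ of $K$.
\item There are pure $j_l\in Q_l$ with $j_l^2=d$ such that, for $w\in F^\times$, conjugation by $(w(j_l))_l$ multiplies $X_k^\pm$ by $(w/\bar w)^{\pm1}$.
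\end{enumerate}
\end{lemma}
\begin{proof}
The element $\xi+\bar\xi\in\g$ is semisimple since $G$ is anisotropic, so it has the form recalled above. Discard the triples with $\alpha_k=0$ and, after changing signs, add up those with equal $\alpha_k^2$. This gives (1). Since $[\bar\xi,\xi]=\sum\alpha_k^2H_k$, the span $\mathfrak s$ of the triples is the subalgebra generated by $\xi$ and $\bar\xi$. It is thus defined over $K$, and we take for $\iota$ the corresponding simply connected group, which is anisotropic. The derivation of $\mathfrak s$ equal to $\pm\omega$ on $X_k^\pm$ is defined over $K$. Writing it as $\frac12\ad (j_l)_l$, we get (3).
\end{proof}

Let $x\in Y(K)$ and $y=\exp(\xi)x$ with $\xi\in\g_x^-$. Suppose that $\xi=\sum a_kX_k^-$ and $\bar\xi=\sum b_kX_k^+$ for commuting triples with $X_k^\pm\in\g_x^\pm$. In the $k$th copy of $\SL_2$, the groups $P_x,\bar P_x,P_y,\bar P_y$ cut out the stabilizers of the lines spanned by $(1,0)$, $(0,1)$, $(1,a_k)$, $(b_k,1)$. As $P_y$ and $\bar P_y$ are opposite, $a_kb_k\ne1$. So there is $s\in\prod_k\SL_2(\bar K)$ carrying the first two lines to the last two, and $c_y=sc_xs^{-1}$. Put
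$$
\Pi_k=\frac1{1-a_kb_k}\begin{pmatrix}1&-b_k\\ a_k&-a_kb_k\end{pmatrix}.
$$
Computing in the copies of $\SL_2$, we obtain
\begin{equation}\label{E:dict}
\begin{gathered}
c_y(\tau)c_x(\tau)^{-1}=\bigl((1+(\tau-1)\Pi_k)\,\mathrm{diag}(\tau^{-1},1)\bigr)_k,\\
h_y-h_x=\bigl(\Pi_k-\mathrm{diag}(1,0)\bigr)_k .
\end{gathered}
\end{equation}
Now take the triples of Lemma \ref{L:poly}, so that $a_k=b_k=\alpha_k$, and put $(j'_l)=s(j_l)s^{-1}$. This element is $K$-rational, because $(j'_l-j_l)$ corresponds to $2\omega(h_y-h_x)\in\g$. For $z=w/\bar w$ we have
\begin{equation}\label{E:ratio}
c_x(z)c_y(z)^{-1}=\iota\bigl((w(j_l)\,w(j'_l)^{-1})_l\bigr).
\end{equation}
We call $\sigma_l=\sigma(j_l,j'_l)\in L_l$ the \emph{invariants} of the pair $(x,y)$. Their conjugates over $K$ are the numbers
\begin{equation}\label{E:sigma}
-4\alpha_k^2/(1-\alpha_k^2)^2 .
\end{equation}
In particular $\sigma_l\ne0$, so $j'_l\notin L_l(j_l)$. For $y\ne x$ and $z\ne1$, every component in (\ref{E:ratio}) is therefore noncentral, and so is the ratio itself. This proves the ``if'' part of Theorem \ref{T:Main}.

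All these constructions apply over any extension $\KK$ of $K$ over which $G$ remains anisotropic.

\begin{lemma}\label{L:gen}
Let $\KK$ be such an extension, $y\in Y(\KK)$, and $V$ a valuation ring of $\KK$ containing $K$. For a Zariski-dense set of $g\in G(K)$, the point $y$ lies in the big cell of $go$ and the inverses of the invariants of $(go,y)$ are integral over $V$.
\end{lemma}
\begin{proof}
Over $\bar K$ we have $Y=G/P\times G/\bar P$. Let $J$ be the invariant polynomial on $\g_o^-\oplus\g_o^+$ with values $\prod_{k=1}^r\alpha_k^2$. Let $\Omega\subset Y$ be the open set of pairs $(\exp(\xi)P,\exp(\eta)\bar P)$ with $J(\xi+\eta)\ne0$.

We claim that $\Omega$ meets every $G$-orbit. The orbits correspond to the double cosets of the Weyl group of $P\cap\bar P$ in that of $G$. By \cite{RRS}, these double cosets are represented by products of reflections in the $r$ strongly orthogonal roots. So each orbit contains a pair $(sP,\bar P)$ with $s\in\SL_2^r$. A general element of $\SL_2^r$ moves it to a pair with $\xi=\sum a_kX_k^-$, $\eta=\sum b_kX_k^+$ and all $a_k,b_k\ne0$. There $J=\prod a_kb_k\neq0$, as claimed.

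Extend $V$ to the algebraic closure of $\KK$, and let $\tilde y$ be the reduction of $y$ in the projective variety $Y$. The set of $g\in G(K)$ with $g^{-1}\tilde y\in\Omega$ is Zariski-dense. For such $g$, the coordinates $\xi,\bar\xi$ of $g^{-1}y$ are integral and $J(\xi+\bar\xi)$ is a unit. Hence all the $\alpha_k^2$ are units, and the lemma follows from (\ref{E:sigma}).
\end{proof}

\section{A condition for containing an elementary subgroup}\label{S:Cond}

\begin{prop}\label{P:Cond}
Let $N\subset G(K)$ be normal in $\tilde G(K)$. Suppose that for some $z_0\in\T(K)$, $z_0\ne\pm1$, the coset $c_x(z_0)N$ does not depend on $x\in Y(K)$. Then $N\supset E(\mathfrak a)$ for a nonzero ideal $\mathfrak a$. If $R=K$, then $N\supset G(K)^+$.
\end{prop}

We need two lemmas. The first is an algebraic form of the Bianchi permutability relation for simple factors of rational loops, and its proof is the usual one; cf.\ \cite{TU}, \cite{BDPP}. Note that $\tilde G(F)$ acts on $Y(K)$. For $p\in F\setminus K$ put $b_p(t)=(t-p)/(t-\bar p)\in\T(K(t))$.

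\begin{lemma}\label{L:exch}
Let $p,q\in F\setminus K$ with $q\ne p,\bar p$, and let $x,y\in Y(K)$. Put $x'=c_y(b_p(q))x$ and $y'=c_x(b_q(p))y$. Then
$$
c_{x'}(b_q(t))\,c_y(b_p(t))=c_{y'}(b_p(t))\,c_x(b_q(t)).
$$
\end{lemma}
\begin{proof}
Let $g\in\tilde G(\bar K[[\tau]])$, and suppose that $g(0)$ carries $P_x$ to $P_{x'}$. We claim that $c_{x'}(\tau)\,g\,c_x(\tau)^{-1}$ has no pole. Multiplying by a constant reduces this to the case $x'=x$. Then $g=\exp(\tau\xi)g_1$, where $\xi\in\g_x^-[[\tau]]$ and $g_1$ is an integral point of the normalizer of $P_x$. Conjugation by $c_x(\tau)$ keeps both factors integral, proving the claim.

Consider now
$$
\Phi=c_{x'}(b_q)\,c_y(b_p)\,c_x(b_q)^{-1}\,c_{y'}(b_p)^{-1}\in\tilde G(K(t)).
$$
The claim shows that the product of the first three factors is regular at $q$, and that the product of the last three is regular at $p$. So $\Phi$ is regular at $p,q$, and by conjugation at $\bar p,\bar q$. A morphism from $\mathbb P^1$ to an affine variety is constant, and $\Phi(\infty)=1$.
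\end{proof}

Let $\pi\colon\g_F\to\g_o^-$ be the projection, and let $\mathcal M$ be the additive group generated by the $\pi(h_x)$, $x\in Y(K)$. The group $G_{\rm ad}(K)$ permutes the $h_x$. So their additive span is an $R$-module, and it spans $\omega\g$ over $K$. Hence $\mathcal M$ is an $R$-module that spans $\g_o^-$ over $K$. The rotations about $o$ show that $\mathcal M$ is also stable under multiplication by $\T(K)\subset F^\times$.

\begin{lemma}\label{L:unip}
Let $\zeta\in F^\times$, $\nu=\zeta\bar\zeta$ and $\delta=(\zeta-1)(1-\nu)\zeta^{-2}$. The subgroup $\Delta\subset\tilde G(F)$ generated by the $c_x(\zeta)$, $x\in Y(K)$, contains $\exp(\delta\mathcal M)$.
\end{lemma}
\begin{proof}
Let $\gamma=c_x(\zeta)$ and $y=\bar\gamma o$. We have $\gamma^{-1}\bar\gamma=c_x(\nu^{-1})$, so $\gamma^{-1}$ carries the opposite pair $(P_y,\bar P_y)$ to $(c_x(\nu^{-1})P,\bar P)$. Thus $c_x(\nu^{-1})P=\exp(\eta)P$ for a unique $\eta\in\g_o^-$, and $\gamma^{-1}c_y\gamma=\exp(\eta)c_o\exp(-\eta)$. Consequently, $\Delta$ contains
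$$
\gamma^{-1}c_y(\zeta)\gamma\,c_o(\zeta)^{-1}=\exp\bigl((1-\zeta^{-1})\eta\bigr).
$$
We claim that
\begin{equation}\label{E:eta}
\eta=(1-\nu)\zeta^{-1}\,\pi(h_{x''}),\qquad x''=c_o(\zeta^{-1})x .
\end{equation}
Both sides are rational functions of $x$, regular at all $K$-points, so we may assume that $x=\exp(\xi)o$. Then $x''=\exp(\zeta\xi)o$. With the triples of Lemma \ref{L:poly}, formulas (\ref{E:dict}) give
$$
\eta=\sum_k\frac{(1-\nu)\alpha_k}{1-\nu\alpha_k^2}X_k^-,\qquad
\pi(h_{x''})=\sum_k\frac{\zeta\alpha_k}{1-\nu\alpha_k^2}X_k^- ,
$$
which proves (\ref{E:eta}). It remains to note that $x''$ runs through $Y(K)$ and that $\exp$ is a homomorphism on $\g_o^-$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:Cond}]
The common coset $c_x(z_0)N$ is central in $\tilde G(K)/N$. For $z\in\T(K)$, consider the additive group
$$
V(z)=\{\xi\in\g_o^-\mid c_{\exp(\xi)x}(z)N=c_x(z)N\ \text{ for all }x\in Y(K)\}.
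$$
By hypothesis, $V(zz_0)=V(z)$. Suppose that $z\ne\pm1,z_0^{\pm1}$. Apply Lemma \ref{L:exch} with $p=1+z_0$ and $q=1+z$, and set $t=0$. Since $b_p(0)=z_0$ and $b_q(0)=z$, we get $c_{x'}(z)N=c_x(z)N$ for $x'=c_y(\zeta)x$, where $\zeta=b_p(q)$. So the function $x\mapsto c_x(z)N$ is $\Delta$-invariant, and $V(z)\supset\delta\mathcal M$ by Lemma \ref{L:unip}. Here
$$
\delta=\frac{(z_0-\bar z_0)^2(z-\bar z)}{(z-z_0)^2(\bar z-z_0)} .
$$
Multiplication by the denominator preserves $\mathcal M$, so
$$
V(z)\supset(z_0-\bar z_0)^2(z-\bar z)\mathcal M.
$$
This inclusion is trivially true for the four excluded values of $z$. Apply it to both $z$ and $zz_0$. As $(zz_0-\bar z\bar z_0)-z_0(z-\bar z)=\bar z(z_0-\bar z_0)$, we obtain $V(z)\supset(z_0-\bar z_0)^3\mathcal M$ for all $z$. The right-hand side is an $R$-module spanning $\g_o^-$ over $K$, so it contains $\mathfrak a\Lambda$ for some $\mathfrak a\ne0$. Hence $N\supset E(\mathfrak a)$.

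If $R=K$, this shows that $c_x(z)N$ is constant on the big cell of $o$. The hypothesis does not involve $o$, so the same holds on every big cell. Any two points lie in a common big cell, and therefore $N\supset G(K)^+$.
\end{proof}

\section{On subgroups of the norm one torus}\label{S:Level}

\subsection{Definitions and elementary properties}
Let $L$ be an extension of $K$ in which $d$ is not a square. The formula
$$
e(t)=\frac{1+t\omega}{1-t\omega}
$$
defines a bijection $\mathbb P^1(L)\to\T(L)$. Let $O_L$ be the subring of $L$ generated by the traces $z+\bar z$, $z\in\T(L)$. As in Lemma \ref{L:ring}, its fraction field is $L$. (For a number field $L$, its integral closure is the ring of $S$-integers, where $S$ consists of the archimedean places and the places that split in $L(\omega)$.) The \emph{level} of a subgroup $Z\subset\T(L)$ is the $O_L$-module
$$
\ell(Z)=\{a\in L\mid e(t+ar)/e(t)\in Z\ \text{ for all }t\in L,\ r\in O_L\}.
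$$
We call $Z$ \emph{thick} if $\ell(Z)\ne0$. Thick subgroups are infinite, and a finite intersection of thick subgroups is thick. The first part of the next lemma is essentially due to Dress \cite{Dr}.

\begin{lemma}\label{L:Dress}
\begin{enumerate}
\item The localizations of the $K$-algebra $KO_L$ at prime ideals are valuation rings of $L$. In particular, $KO_L$ is integrally closed.
\item If $L/K$ is finite and $Z\subset\T(L)$ is thick, then $Z\cap\T(K)$ is thick in $\T(K)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The traces of $e(t)$ and $e(1)e(t)$ show that $KO_L$ contains $f=1/(1-dt^2)$ and $tf$, hence also $t^2f$, for every $t\in L$. Since $f-dt^2f=1$, one of $f$ and $t^2f$ is a unit at a given prime. Accordingly, $t$ or $t^{-1}$ lies in the localization.

(2) Here $KO_L=L$. So for $0\ne a\in\ell(Z)$ there is a nonzero $b\in O_K$ with $b/a\in O_L$, and then $b\in\ell(Z\cap\T(K))$.
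\end{proof}

\subsection{A lower bound for the level}
The next argument produces translations inside a subgroup of $\mathrm{PGL}_2(L)$ normalized by a nonsplit torus; compare \cite{Ko}. Put $\lambda_0=2/(1-d)$.

\begin{lemma}\label{L:level}
Let $\kappa\in L$, and suppose that $e(\kappa t)/e(t)\in Z$ for all $t\in L$. Then $\lambda_0(\kappa^2-1)\in\ell(Z)$.
\end{lemma}
\begin{proof}
If $\kappa=0$ then $Z=\T(L)$, so let $\kappa\ne0$. Let $\Gamma$ be the group of projective transformations preserving the function $t\mapsto e(t)Z$. It contains multiplication by $\kappa$. For $s\in L$ put $\rho_s(t)=(t+s)/(1+dst)$, so that $e(\rho_st)=e(s)e(t)$. Since $e(s/\kappa)Z=e(s)Z$, the group $\Gamma$ contains
$$
g_s(t)=\rho_{-s/\kappa}(\kappa\rho_s(t))=\frac{(\kappa-ds^2\kappa^{-1})t+(\kappa-\kappa^{-1})s}{1-ds^2}.
$$
Write $\im(a+b\omega)=b$. Then $g_sg_{-s}^{-1}$ is the translation by $(\kappa-\kappa^{-1})\im e(s)$. Conjugating by $\kappa$, we get the translation by $(\kappa^2-1)\im e(s)$. The additive span of $\im\T(L)$ is an $O_L$-module, because $(u+\bar u)\im z=\im(uz)+\im(\bar uz)$. It contains $\im e(1)=\lambda_0$, and the lemma follows.
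\end{proof}

\section{On normal subgroups in quaternion algebras}\label{S:Rhomb}

Let $Q$ be a quaternion division algebra over an extension $L$ of $K$, and put $H=\SL_{1,Q}(L)$. For a pure $j\in Q$ with $j^2=d$ and a subgroup $M\subset H$, set
$$
Z_j(M)=\{z\in\T(L)\mid z(j)\in M\}.
$$
We write ${}^gh=ghg^{-1}$ and $[g,h]=ghg^{-1}h^{-1}$. For Hamilton's quaternions, the following identity computes the holonomy around a spherical rhombus.

\begin{lemma}\label{L:rhomb}
Let $m\in Q^\times$ and $\kappa=\re({}^mj\cdot j)/d$. For $t\in L$ put $w=1+tj$ and $w'=j(1-\kappa tj)$. Then
$$
[m,w']\cdot{}^{w'w}[m,w']=\bigl(e(\kappa t)/e(t)\bigr)(j).
$$
\end{lemma}
\begin{proof}
The quaternion $p=[m,w']\,w'w=({}^mj-\kappa td)(1+tj)$ has real part zero. Hence $p^2=-\mathrm{Nrd}(w'w)$, and the left-hand side equals
$$
p^2(w'w)^{-2}=\frac{(1+\kappa tj)(1-tj)}{(1-\kappa tj)(1+tj)} .\qedhere
$$
\end{proof}

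\begin{prop}\label{P:thick}
If $M$ is a noncentral normal subgroup of $H$, then $Z_j(M)$ is thick.
\end{prop}
\begin{proof}
Suppose first that $L(j)^\times$ normalizes $M$. By Zariski-density there is $m\in M$ with $\kappa^2\ne1$, and the assertion follows from Lemmas \ref{L:rhomb} and \ref{L:level}. In general it is therefore enough to find a noncentral element of $M\cap L(j)$, since its normal closure in $H$ is normalized by $L(j)^\times$.

The subgroup $M\cap{}^jM$ contains $[M,{}^jM]$ and so is noncentral. Thus we may assume that $j$ normalizes $M$. Choose $m\in M$ with $\kappa^2\ne1$, and write $L(m)=L(\sqrt{d_1})$. Choose $\alpha,\beta\in L$ with $d_1(\alpha^2-\beta^2)=d(1-\kappa^2)$, and put
$$
\gamma=d-d_1\alpha^2=d\kappa^2-d_1\beta^2 .
$$
For infinitely many $t\in L$ we have $1-\gamma t^2=x^2$ with $x\in L$. For such $t$,
$$
\mathrm{Nrd}(1+tj)=x^2-d_1(\alpha t)^2,\qquad \mathrm{Nrd}(1-\kappa tj)=x^2-d_1(\beta t)^2 .
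$$
Hence $w$ and $w'$ lie in the group $\langle j\rangle H L(m)^\times$, every element of which conjugates $m$ into $M$. By Lemma \ref{L:rhomb}, $(e(\kappa t)/e(t))(j)\in M$. This element is noncentral for all but finitely many $t$.
\end{proof}

We also need an estimate that is uniform in $L$ and $Q$. Fix $w_1,w_2\in F^\times$ such that the elements $u_r=w_r/\bar w_r$ of $\T(K)$ are different from $1$ and have different traces.

\begin{prop}\label{P:unif}
There is $b\in K^\times$, depending only on $d,u_1,u_2$, with the following property. Let $j,j'\in Q$ be pure with square $d$, and let $M$ be generated by the commutators $[w_r(j),h]$, where $r=1,2$ and $h\in H$. Then $b\,\sigma(j,j')$ lies in the levels of both $Z_j(M)$ and $Z_{j'}(M)$.
\end{prop}
\begin{proof}
Let $U=H\cdot L(j)^\times$. Comparing reduced norms shows that $U\supset L(j')^\times$. The group $M$ is normal in $U$, and all $U$-conjugates of $w_r(j)$ are central in $U/M$.

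Put $k_r=1-(u_r+\bar u_r)/2$ and $f_r(T)=(1-k_rT)^2-1$. As $k_1,k_2$ are nonzero and distinct, there is a nonzero $b_1\in O_K$ with $b_1T\in O_Kf_1+O_Kf_2$. Let $i,i'$ be pure with square $d$. Decomposing $i$ into parts commuting and anticommuting with $i'$, we find
\begin{equation}\label{E:cos}
\re\bigl({}^{w_r(i')}i\cdot i\bigr)/d=1-k_r\,\sigma(i,i').
\end{equation}
Now let $i\in\{j,j'\}$, and let $i'$ be $U$-conjugate to $j$. Apply Lemma \ref{L:rhomb} to $i$ and $m=w_r(i')$. The left-hand side there lies in $M$, so Lemma \ref{L:level} gives $\lambda_0f_r(\sigma(i,i'))\in\ell(Z_i(M))$. Hence
$$
\lambda_0b_1\,\sigma(i,i')\in\ell(Z_i(M)).
$$
Taking $i=j'$ and $i'=j$ gives $\lambda_0b_1\sigma(j,j')\in\ell(Z_{j'}(M))$. Next take $i=j$ and $i'={}^{w_r(j')}j$. By (\ref{E:cos}) we have $\sigma(i,i')=-f_r(\sigma(j,j'))$, so $\lambda_0b_1^2\sigma(j,j')\in\ell(Z_j(M))$. Thus $b=\lambda_0b_1^2$ has the stated property.
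\end{proof}

\section{Proof of the Main Theorem}\label{S:Proof}

Let $N$ be a noncentral normal subgroup of $G(K)$. We will find a subgroup of $N$ that satisfies the hypothesis of Proposition \ref{P:Cond}. Choose $m\ge1$ and a $K$-homomorphism $\lambda\colon\T\to G$ such that $\lambda(z)$ and $c_o(z^m)$ induce the same automorphism of $G$. Call a $K$-homomorphism $\mu\colon\T\to G$ \emph{good} if the subgroup $\mu^{-1}(N)$ of $\T(K)$ is thick.

\begin{prop}\label{P:one}
The homomorphism $\lambda$ is good.
\end{prop}
\begin{proof}
We begin with an observation. Let $\iota$ be as in Lemma \ref{L:poly}, with $\xi\ne0$. Suppose that $\iota^{-1}(N)$ contains an element all of whose components are noncentral. Taking commutators, we see that $\iota^{-1}(N)$ meets each factor in a noncentral normal subgroup. By Proposition \ref{P:thick} and Lemma \ref{L:Dress}(2), the nontrivial homomorphism $\mu_\iota(z)=\iota((z(j_l))_l)$ is then good.

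Choose $n\in N$ such that $no$ lies in the big cell of $o$ and $no\ne o$. We have
$$
c_o(z^m)c_{no}(z^m)^{-1}=[\lambda(z),n]\in N.
$$
By (\ref{E:ratio}), the observation applies to the pair $(o,no)$. It gives a nontrivial good homomorphism $\mu$ that commutes with $\lambda$.

Let $S$ be maximal among the $K$-tori of $G$ that split over $F$ and contain the images of $\lambda$ and $\mu$. Then $S_F$ is a maximal split torus of $G_F$. Indeed, the maximal $F$-split central torus of $Z_G(S)$ is defined over $K$, so it equals $S$. If the derived group of $Z_G(S)$ had a proper parabolic $F$-subgroup $P'$, then by Lemma \ref{L:opp} we could enlarge $S$ using the center of $P'\cap\bar P'$.

Since $S$ is anisotropic, conjugation acts by $-1$ on its characters, and $X_*(S)=\mathrm{Hom}_K(\T,S)$. The good cocharacters form a subgroup. The relative root system $\Phi=\Phi(G_F,S)$ is irreducible. It is reduced, because the nonzero coweight $c_o$ takes only the values $0,\pm1$ on it.

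Let $\mu'\in X_*(S)$ be good, and let $a\in\Phi$ satisfy $\langle a,\mu'\rangle\ne0$. Apply Lemma \ref{L:poly} to the $K$-subalgebra
$$
\g_{-a}\oplus\mathrm{Lie}\,Z_G(S)\oplus\g_a
$$
and any nonzero $\xi\in\g_{-a}$. For a suitable $z$, the element $\mu'(z)$ lies in $N$ and acts on each factor as conjugation by a noncentral quaternion. Its commutator with a general element of the image of $\iota$ allows us to apply the observation, so $\mu_\iota$ is good. The image of $\mu_\iota$ centralizes $S$, hence lies in $S$. Its Lie algebra lies in $[\g_a,\g_{-a}]$, so $\mu_\iota$ is proportional to $a^\vee$.

Starting from $\mu$ and using irreducibility, we conclude that every coroot has a good nonzero multiple. So a nonzero multiple of $\lambda$ is good. As $m$ was only required to admit a lift $\lambda$, we replace $m$ and $\lambda$ by this multiple; it is this choice of $\lambda$ that is meant in the statement and in what follows.
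\end{proof}

Replace $N$ by the normal closure in $G(K)$ of $N\cap\lambda(\T(K))$. The rotations about $o$ centralize these generators, so $N$ is now normal in $\tilde G(K)$. As $\lambda^{-1}(N)$ is infinite, we can fix $u_1,u_2$ as in Proposition \ref{P:unif} such that each $c_o(u_r)$ acts on $G$ as conjugation by an element of $N$. The same then holds for $c_x(u_r)$ whenever $x\in G(K)o$.

The group $G(K)$ may have infinitely many orbits on $Y(K)$, and we need one rotation angle that works for all of them. Let $\KK=K(Y)$, and let $y\in Y(\KK)$ be the generic point. The extension $\KK/K$ is purely transcendental, so $G$ stays anisotropic over $\KK$. Let $\mathcal N$ be the normal closure of $N$ in $G(\KK)$; it is normal in $\tilde G(\KK)$.

\begin{prop}\label{P:all}
There is $z_0\in\T(K)$, $z_0\ne\pm1$, with $c_o(z_0)c_y(z_0)^{-1}\in\mathcal N$.
\end{prop}
\begin{proof}
Put $B=KO_{\KK}$. For $x,x'\in Y(\KK)$, consider the subgroup
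$$
Z(x,x')=\{z\in\T(\KK)\mid c_x(z^2)\mathcal N=c_{x'}(z^2)\mathcal N\}
$$
and the $B$-module $I(x,x')=K\cdot\ell(Z(x,x'))$. An element belongs to $I(x,x')$ exactly when its product with some nonzero element of $O_K$ belongs to $\ell(Z(x,x'))$. Therefore
\begin{equation}\label{E:tri}
I(o,y)\supset I(x,o)\cap I(x,y).
\end{equation}

\smallskip
\emph{Claim.} Let $x\in G(K)o$, let $x'\in Y(\KK)$ lie in the big cell of $x$, and let $\sigma_l\in L_l$ be the invariants of $(x,x')$. If $f\in\KK$ and all the $f/\sigma_l$ are integral over $B$, then $f\in I(x,x')$.
\smallskip

Indeed, by Lemma \ref{L:Dress}(1) we have $f/\sigma_l\in KO_{L_l}$. So some $K^\times$-multiple $a$ of $f$ lies in $b\sigma_lO_{L_l}$ for all $l$, with $b$ as in Proposition \ref{P:unif}. Let $M_l$ be the subgroup attached there to $j_l\in Q_l$. The rotation $c_x(u_r)$ acts on the $l$th factor as conjugation by $w_r(j_l)$, so $\iota(M_l)\subset\mathcal N$. Let $t\in\KK$, $a'\in aO_{\KK}$ and $z=e(t+a')/e(t)$. By Proposition \ref{P:unif}, both $z(j_l)$ and $z(j'_l)$ lie in $M_l$. Formula (\ref{E:ratio}) with $w=z$ now gives
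$$
c_x(z^2)c_{x'}(z^2)^{-1}=\iota\bigl((z(j_l)z(j'_l)^{-1})_l\bigr)\in\mathcal N .
$$
Thus $a\in\ell(Z(x,x'))$, and the claim is proved.

Let $\mathfrak m$ be a maximal ideal of $B$. By Lemma \ref{L:Dress}(1), $B_{\mathfrak m}$ is a valuation ring containing $K$. By Lemma \ref{L:gen}, there is $x\in G(K)o$ whose big cell contains both $y$ and $o$, such that the inverses of the invariants of $(x,y)$ are integral over $B_{\mathfrak m}$. They become integral over $B$ after multiplication by some $f\in B\setminus\mathfrak m$, and so $f\in I(x,y)$. The invariants of $(x,o)$ are algebraic over $K$, so also $f\in I(x,o)$. By (\ref{E:tri}), the ideal $I(o,y)\cap B$ is not contained in $\mathfrak m$.

Since $\mathfrak m$ was arbitrary, $1\in I(o,y)$. Hence $\ell(Z(o,y))\cap K$ is nonzero, and therefore infinite. We take $z_0=e(a)^2$ for any $a$ in this set with $e(a)^2\ne\pm1$.
\end{proof}

It remains to specialize. If $G$ is anisotropic over a field $k\supset K$, then $G(k((t)))=G(k[[t]])$. To see this, note that $\g(k)$ has no nonzero nilpotent elements. So $\g(k[[t]])$ is exactly the set of $X\in\g(k((t)))$ for which $\ad X$ has integral characteristic polynomial. It is thus stable under $G(k((t)))$, and it suffices to recall that $G\to G_{\rm ad}$ is finite. In particular, $G$ is anisotropic over $k((t))$.

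Now let $x\in Y(K)$. Local parameters at $x$ embed $\KK$ in $K((t_1))\cdots((t_s))$. Setting $t_s,\dots,t_1$ successively equal to zero gives a homomorphism $G(\KK)\to G(K)$. It is the identity on $G(K)$, so it maps $\mathcal N$ into $N$. On elements regular at $x$ it is evaluation at $x$. By Proposition \ref{P:all}, we get $c_o(z_0)c_x(z_0)^{-1}\in N$ for every $x\in Y(K)$. Proposition \ref{P:Cond} now completes the proof of Theorem \ref{T:Main}. \hfill$\Box$

\begin{proof}[Proof of Corollary \ref{C:Tits}]
If $\mathcal A=\varnothing$ then $R=K$. The argument just given and the last assertion of Proposition \ref{P:Cond} show that every noncentral normal subgroup contains $G(K)^+$, which is itself noncentral and normal.

In any case, we have
$$
\Ad c_o(e(t))-1=t\ad(\omega h_o)\bigl(1+\Ad c_o(e(t))\bigr).
$$
So for $\mathfrak a\ne0$, the normal subgroup $G(\mathfrak a)$ contains $\lambda(e(t))$ for infinitely many $t$, and is noncentral. If $\mathcal A\ne\varnothing$, then $R$ is not a field, so its nonzero ideals have zero intersection. By Lemma \ref{L:ring}, the intersection of the groups $G(\mathfrak a)$ is central.
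\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Sp}]
Choose an orthogonal basis, a nonzero pure $j\in Q$, and put $F=K(j)$. The matrices $J=\mathrm{diag}(j,\dots,j)$ and $J'=\mathrm{diag}(-j,j,\dots,j)$ are conjugate under $G(\bar K)$. Conjugations by $w(J)$ and $w(J')$, $w\in F^\times$, are the rotations about two points of $Y(K)$, where $P$ is the stabilizer of a Lagrangian subspace. Their ratios are the quasi-reflections $\mathrm{diag}(z(j),1,\dots,1)$, $z\in\T(K)$.

If $\mathcal A=\varnothing$, then by Corollary \ref{C:Tits} a noncentral normal subgroup contains these elements for every basis and every $j$. It thus contains all quasi-reflections. These generate $G(K)$, because in an anisotropic space any two distinct vectors of equal length are related by a quasi-reflection along their difference. The converse follows from Corollary \ref{C:Tits}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Centr}]
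By Corollary \ref{C:Tits} we may assume that $R\ne K$. Every maximal ideal of $R$ is the center of a valuation in $\mathcal A$, so $R$ is semilocal and has nonzero Jacobson radical. Choose $\mathfrak a\ne0$ with $N\supset E(\mathfrak a)$.

For $g$ near $1$ in the Zariski topology we have $go=\exp(\xi(g))o$. The coordinates of $\xi(g)$ are quotients $f_k/f_0$ of polynomials over $K$ in the entries of $\Ad g-1$. Here $f_0$ has constant term $1$, the other $f_k$ have no constant term, and the formula holds wherever $f_0\ne0$. By Lemma \ref{L:ring}, for a sufficiently small nonzero ideal $\mathfrak b$ and all $g\in G(\mathfrak b)$, the value of $f_0$ is a unit of $R$ and the other $f_k$ take values in $\mathfrak a$. Then $\xi(g)\in\mathfrak a\Lambda$, and $[g,c_o(z)]=c_{go}(z)c_o(z)^{-1}\in E(\mathfrak a)$.
\end{proof}

\end{document}
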